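# Sharp $L^p$ ranges for constant-coefficient elliptic systems: Schrödinger operators, Lipschitz domains and elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A strongly coupled Schrödinger operator with constant symmetric leading coefficients and a nonnegative scalar potential generates a semigroup on $L^p(\mathbb R^d)$ when $|1/p-1/2|\le 1/d$. We prove that this range is optimal, even for smooth potentials. The same construction shows that Shen's range $p<2(d-1)/(d-3)+\varepsilon$ for the Dirichlet problem on Lipschitz domains is optimal for second-order systems in every dimension $d\ge4$, and that the Agmon–Miranda maximum principle fails there. Both statements hold already for homogeneous anisotropic elasticity. In dimension three we construct unbounded finite-energy displacements of a cubic crystal clamped along four cones.

## 1. Results

Throughout, $d\ge3$, $\nu=(d-2)/2$ and $2^*=2d/(d-2)$. Call
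$$L=-\sum_{h,k}A^{hk}\partial_h\partial_k$$
*admissible* if the $A^{hk}$ are constant real $m\times m$ matrices and $L(\xi)=\sum A^{hk}\xi_h\xi_k$ is symmetric and positive definite for $\xi\neq0$.

Call $L$ an *elasticity operator* if $m=d$ and $\langle L(\xi)w,w\rangle=W(\xi\odot w)$ for real $w$. Here $\xi\odot w=\frac12(\xi w^T+w\xi^T)$, and $W$ is a positive definite quadratic form on symmetric matrices.

### 1.1. Schrödinger operators

If the leading part is scalar, a Schrödinger system with a nonnegative symmetric potential generates a semigroup on every $L^p$; see [1]. For strongly coupled systems, Angiuli, Lorenzi and Mangino proved generation for $p$ in an interval around $2$ [2]. In [3] they reached all $1<p<\infty$. They assume there that $V$ commutes with the leading coefficients and that $(DV)V^{-\alpha}$ and $(D^2V)V^{-\alpha}$ are bounded for some $\alpha<1$, or that $V$ is a lower-order perturbation of such a scalar potential.

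This leaves a basic question: does generation on all $L^p$ need any condition on the potential beyond positivity? The known counterexamples to $L^p$ generation [7, 9] rely on discontinuous leading coefficients.

A *realization* of $-L-v$ in $L^q$ is an operator whose domain contains $C_c^\infty$ and which acts as $-L-v$ in the sense of distributions.

**Theorem 1.** Let $2^*<p<\infty$. There are an admissible $L$ and a scalar $v\in C^\infty(\mathbb R^d)$ with
$$1\le v(x)\le C\log^2(2+|x|),\qquad |\nabla v|\le Cv^{3/2},$$
such that every realization of $-L-v$ in $L^p$ or in $L^{p'}$ has empty resolvent set. In particular, none generates a $C_0$-semigroup. For $d=3$, $L$ can be taken to be an elasticity operator.

Both $2^*$ and $3/2$ are exact thresholds, by the next proposition. Part (a) is a standard application of Davies' method [6].

**Proposition 2.**

(a) If $L$ is admissible, $0\le v\in L^\infty_{\rm loc}$ and $|1/p-1/2|\le1/d$, then a realization of $-L-v$ generates a bounded analytic semigroup on $L^p$.

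(b) Let $Q^{hk}$ be bounded, uniformly continuous matrices satisfying the Legendre–Hadamard condition. Let $V$ be a locally Lipschitz matrix function with $|\operatorname{Im}\langle Vw,w\rangle|\le K\operatorname{Re}\langle Vw,w\rangle$ for some $K>0$. Suppose that
$$\beta(\tau):=\operatorname*{ess\,sup}_x\,|(V+\tau)^{-1}|^{1/2}\sum_j|(\partial_jV)(V+\tau)^{-1}|\longrightarrow0\qquad(\tau\to\infty).$$
Then for every $1<p<\infty$ the operator $\sum Q^{hk}\partial_h\partial_k-V$, with domain $\{u\in W^{2,p}:Vu\in L^p\}$, generates an analytic semigroup on $L^p$.

Part (b) covers scalar $v\ge1$ with $|\nabla v|\le Cv^\alpha$ for any $\alpha<3/2$. It also covers [3, Hypotheses 4.2], and it needs neither commutation nor second derivatives.

### 1.2. Boundary value problems

Let $L$ be admissible and $\Omega$ a bounded Lipschitz domain. The $L^p$ Dirichlet problem asks for a solution of $Lu=0$ with prescribed nontangential limits in $L^p(\partial\Omega)$ and nontangential maximal function $u^*\in L^p(\partial\Omega)$. The best known general results are these.

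- The problem is uniquely solvable for $p$ near $2$ (Dahlberg–Kenig–Verchota, Fabes, Gao; see [5, 8, 17]).
- For $d=3$ it is solvable for $2\le p\le\infty$, and the Agmon–Miranda maximum principle $\|u\|_{L^\infty(\Omega)}\le C\|u\|_{L^\infty(\partial\Omega)}$ holds (Dahlberg–Kenig [4]; see [17]).
- For $d\ge4$ it is solvable for $2-\varepsilon<p<\frac{2(d-1)}{d-3}+\varepsilon$ (Shen [16, 17]). Resolvent estimates in $L^p(\Omega)$ hold for $2\le p<\frac{2d}{d-3}+\varepsilon$ [15].

The exponent $\frac{2(d-1)}{d-3}$ was known to be sharp for equations of order $2\ell\ge4$ when $d\le2\ell+1$ (Pipher–Verchota [14]; see [17]). For second-order systems, to my knowledge, neither its sharpness nor the validity of the maximum principle was settled in any dimension $d\ge4$; compare [17] and [19, §10].

A *homogeneous solution of degree $\lambda$* in a cone $\mathcal C$ is a nonzero function $u=|x|^\lambda U(x/|x|)$, smooth on $\overline{\mathcal C}\setminus\{0\}$, with $Lu=0$ in $\mathcal C$ and $u=0$ on $\partial\mathcal C\setminus\{0\}$. It has finite energy near $0$ exactly when $\operatorname{Re}\lambda>-\nu$. Kozlov and Maz'ya [10] showed that in a Lipschitz graph cone this forces $\operatorname{Re}\lambda>(3-d)/2$.

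**Theorem 3.** Let $d\ge4$, $\mathcal C=\{(x',x_d):x_d<|x'|\}$ and $\Omega=\mathcal C\cap B(0,1)$. For each $\eta>0$ there is an elasticity operator with a homogeneous solution in $\mathcal C$ whose degree satisfies $|\lambda-\frac{3-d}2|<\eta$. Consequently, on the Lipschitz domain $\Omega$:

1. Some elasticity operator has an unbounded $H^1$ solution with Lipschitz boundary values.
2. For each $p>\frac{2(d-1)}{d-3}$, the $L^p$ Dirichlet problem is not solvable for some elasticity operator.
3. For each $p>\frac{2d}{d-3}$, the Dirichlet inverse $L^{-1}$ of some elasticity operator does not map $L^\infty(\Omega)$ into $L^p(\Omega)$.

Without the graph condition, no uniform improvement on the finite-energy bound is possible.

**Theorem 4.** Let $d\ge3$ and $\eta>0$. There is an admissible $L$ with a homogeneous solution satisfying
$$-\nu<\operatorname{Re}\lambda<-\nu+\eta$$
in the complement of at most four circular cones with common vertex $0$. For $d=3$ one can take the elasticity operator of a cubic crystal,
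$$W(e)=(\operatorname{tr}e)^2+4\sum_{i<j}e_{ij}^2+\varepsilon|e|^2 ,\tag{1}$$
with a suitable $\varepsilon>0$.

Thus an exterior cone condition does not make elastic displacements bounded in $\mathbb R^3$. This contrasts with the Wiener-type regularity results for isotropic materials surveyed in [11].

**Method.** We let the symbol nearly degenerate while the excluded cones shrink to rays. The two rates are matched so that the mass of $L(\xi)^{-1}$ times the capacity of the cones stays constant. Singular solutions then appear wherever an explicit finite matrix loses rank. The use of slender cones goes back to Maz'ya, Nazarov and Plamenevskii [12, 13], who work with a fixed operator.

Our elastic materials are anisotropic. We do not settle the corresponding questions for isotropic elasticity with positive energy, or for the Stokes system.

## 2. Inverting $L$ on homogeneous functions

Let $S$ be the unit sphere, $H^t=H^t(S;\mathbb C^m)$ and $\Sigma=\{s\in\mathbb C:|\operatorname{Re}s|<\nu\}$. Define the elliptic operator $\mathcal L(s):H^1\to H^{-1}$ by
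$$L(r^{s-\nu}U)=r^{s-\nu-2}\mathcal L(s)U .$$

Let $\Pi_k$ be the projection onto spherical harmonics of degree $k$, and put
$$\Phi(s)=\sum_k i^{-k}\gamma_k(s)\Pi_k,\qquad 
\gamma_k(s)=2^{s-1}\frac{\Gamma\big(\frac{k+\nu+s}2\big)}{\Gamma\big(\frac{k+\nu+2-s}2\big)} .$$
For smooth $\mu$ and $s\in\Sigma$, Bochner's formula [18, Ch. IV, §4] for the unitary Fourier transform reads
$$\mathcal F(r^{s-\nu-2}\mu)=|\xi|^{-\nu-s}\,\Phi(s)\mu.\tag{2}$$
For a smooth Hermitian matrix function $M$ on $S$, set
$$K_M(s)=\Phi(-\bar s)^*M\,\Phi(s).$$

**Lemma 5.** Let $s\in\Sigma$.

(a) $K_M(s):H^{-1}\to H^1$ is holomorphic in $s$, has norm at most $C\|M\|_{C^d}$ locally uniformly in $s$, and satisfies $K_M(s)^*=K_M(-\bar s)$.

(b) $K_M(s)-K_M(0)$ is compact.

(c) If $M>0$ and $\operatorname{Re}s=0$, then $\langle K_M(s)\mu,\mu\rangle\ge c\|\mu\|_{H^{-1}}^2$.

(d) If $L$ is admissible and $M=L(\xi)^{-1}$, then $\mathcal L(s)K_M(s)=I$.

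(e) On the open set of $\xi$ with $\omega\cdot\xi\ne0$ for all $\omega\in\operatorname{supp}\mu$,
$$\Phi(s)\mu(\xi)=(2\pi)^{-d/2}\Gamma(\nu+s)\,\mu\big(\omega\mapsto(i\omega\cdot\xi)^{-\nu-s}\big).$$

*Proof.* The $\gamma_k(s)$ do not vanish on $\Sigma$. By Stirling's formula, $\gamma_k(s)=k^{s-1}(1+O(1/k))$ locally uniformly. So $\Phi(s):H^t\to H^{t+1-\operatorname{Re}s}$ is an isomorphism. This gives (a) and (c).

By (a), it suffices to prove (b) for polynomial $M$. We have
$$K_M(s)-K_M(0)=\sum_{k,l}i^{l-k}\big[\gamma_l(-s)\gamma_k(s)-\gamma_l(0)\gamma_k(0)\big]\Pi_lM\Pi_k .$$
Only terms with $|k-l|\le\deg M$ occur, and for these the bracket is $O(k^{-3})$. So the operator maps $H^{-1}$ boundedly into $H^2$.

For (d), multiply (2) by $L(\xi)^{-1}$ and invert the Fourier transform, using (2) with $-s$ in place of $s$. The result is $r^{s-\nu}K_M(s)\mu$, which therefore solves $Lu=r^{s-\nu-2}\mu$.

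For (e), use $\int_0^\infty e^{-r(\epsilon+it)}r^{\nu+s-1}dr=\Gamma(\nu+s)(\epsilon+it)^{-\nu-s}$ and let $\epsilon\downarrow0$. Both (d) and (e) extend from smooth $\mu$ by mollification. ∎

Let $F\subset S$ be a finite union of disjoint closed caps. Call $s$ an *exponent* of $(L,F)$ if $\mathcal L(s)U=0$ in $S\setminus F$ for some nonzero $U\in H_0^1(S\setminus F)$. By elliptic regularity, $r^{s-\nu}U$ is then a homogeneous solution of degree $\lambda=s-\nu$ in the cone over $S\setminus F$.

Let $X_F=\{\mu\in H^{-1}:\operatorname{supp}\mu\subset F\}$. This is the annihilator of $H^1_0(S\setminus F)$. If $M=L(\xi)^{-1}$ and
$$0\ne\mu\in X_F,\qquad\langle K_M(s)\mu,\mu'\rangle=0\quad\text{for all }\mu'\in X_F,\tag{3}$$
then $s$ is an exponent. Indeed, $U=K_M(s)\mu$ lies in $H^1_0(S\setminus F)$, and $\mathcal L(s)U=\mu$ by Lemma 5(d).

## 3. A rank criterion for singular solutions

Let $L_0,L_1$ have positive semidefinite symbols, and let $L_\varepsilon=L_0+\varepsilon L_1$ be admissible for $\varepsilon>0$. Put $Z=\{\xi\in S:\det L_0(\xi)=0\}$ and assume
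$$\Lambda_\varepsilon:=\int_S\operatorname{tr}L_\varepsilon(\xi)^{-1}d\xi\longrightarrow\infty\qquad(\varepsilon\to0).$$
Fix a sequence $\varepsilon\to0$ along which $\Lambda_\varepsilon^{-1}L_\varepsilon(\xi)^{-1}d\xi$ converges weakly to a matrix measure $\mathsf M$. This measure is even, positive semidefinite and supported on $Z$, and its trace has mass one.

Since $\operatorname{tr}(L_0L_\varepsilon^{-1})\le m$, we have $\int\operatorname{tr}(L_0\,d\mathsf M)=0$. So if $\ker L_0(\xi)$ is spanned by a unit vector $p_\xi$ for each $\xi\in Z$, then
$$d\mathsf M=p_\xi p_\xi^T\,d(\operatorname{tr}\mathsf M).\tag{4}$$

Let $\omega_1,\dots,\omega_n\in S$ be distinct points with $\omega_a\cdot\xi\neq0$ for all $\xi\in Z$. Put $g(s)=(2\pi)^{-d}\Gamma(\nu+s)\Gamma(\nu-s)$. Define the $nm\times nm$ matrix $G(s)$ by its blocks
$$G_{ab}(s)=g(s)\int_Z(-i\omega_a\cdot\xi)^{s-\nu}(i\omega_b\cdot\xi)^{-s-\nu}\,d\mathsf M(\xi).$$
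It is holomorphic on $\Sigma$ and positive semidefinite on $i\mathbb R$. Averaging over $\pm\xi$ gives
$$G_{ab}(s)=g(s)\int_Zc_{ab}\,|\omega_a\cdot\xi|^{s-\nu}|\omega_b\cdot\xi|^{-s-\nu}\,d\mathsf M(\xi),\tag{5}$$
where $c_{ab}=\cos\pi s$ if $\omega_a\cdot\xi$ and $\omega_b\cdot\xi$ have the same sign, and $c_{ab}=\cos\pi\nu$ otherwise.

Let $F_\delta$ be the union of the closed caps of radius $\delta$ centred at the $\omega_a$.

**Proposition 6.** Suppose that $0\le s_0<\nu$ and $\operatorname{rank}G(s_0)<\max_{s\in\Sigma}\operatorname{rank}G(s)$. Then for every $\eta>0$ there are $\varepsilon,\delta>0$ such that $(L_\varepsilon,F_\delta)$ has an exponent $s$ with $|s-s_0|<\eta$ and $\operatorname{Re}s>0$.

*Proof.* **Step 1: charges on small caps.** Write $X_\delta=X_{F_\delta}$. Since $\dim S\ge2$, no nonzero element of $H^{-1}$ has finite support. So the spaces $X_\delta$ decrease to $\{0\}$. Hence the restriction of any compact operator to $X_\delta$ tends to zero in norm as $\delta\to0$.

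Let $\kappa_\delta$ be the supremum of $|\mu(1)|$ over scalar $\mu$ supported in one cap of radius $\delta$ with $\|\mu\|_{H^{-1}}\le1$. By the preceding remark, $\kappa_\delta\to0$. Also $\kappa_\delta$ is continuous in $\delta$, because caps of nearby radii are related by diffeomorphisms $C^1$-close to the identity.

Choose $q>2$ with $H^1(S)\subset L^q(S)$. Testing with the indicator of the cap gives $\kappa_\delta\ge c\delta^{(d-1)/q}$. Therefore
$$\delta^{(d-1)/2}=o(\kappa_\delta).$$

Define $J:X_\delta\to\mathbb C^{nm}$ by $(J\mu)_a=\kappa_\delta^{-1}\mu_a(1)$, where $\mu_a$ is the part of $\mu$ on the $a$-th cap. By the definition of $\kappa_\delta$, the map $J$ and a suitable right inverse are bounded uniformly in $\delta$.

Let $f$ be smooth near $\omega_a$. Cutting off $f-f(\omega_a)$ at scale $\delta$ gives a function with $H^1$ norm at most $C\delta^{(d-1)/2}\|f\|_{C^1}$. Hence, for $\mu\in X_\delta$,
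$$\mu(f)=\kappa_\delta\Big(\sum_af(\omega_a)(J\mu)_a+o(1)\|f\|_{C^1}\|\mu\|_{H^{-1}}\Big).\tag{6}$$

**Step 2: the joint limit.** Choose a smooth $\chi:S\to[0,1]$, equal to $1$ near $Z$, such that no $\omega_a\cdot\xi$ vanishes on $\operatorname{supp}\chi$. Write
$$M_\varepsilon:=L_\varepsilon(\xi)^{-1}=N_\varepsilon+\chi(M_\varepsilon-I),\qquad N_\varepsilon=(1-\chi)M_\varepsilon+\chi I .$$
Then $N_\varepsilon\to N_0>0$ in $C^\infty$. Give $X_\delta$ the inner product $\langle K_{N_0}(0)\mu,\mu'\rangle$. By Lemma 5(c) and Step 1, the matrix $JJ^*$ lies in a fixed compact set $\mathcal P$ of positive definite matrices for all small $\delta$.

Fix $T>0$. Along our sequence $\varepsilon\to0$, choose $\delta\to0$ so that
$$\Lambda_\varepsilon\kappa_\delta^2=T .$$
Let $\mathcal K_\varepsilon(s)$ be the operator on $X_\delta$ representing the form $\langle K_{M_\varepsilon}(s)\mu,\mu'\rangle$. We claim that
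$$\mathcal K_\varepsilon(s)=I+TJ^*G(s)J+o(1)\tag{7}$$
in operator norm, locally uniformly on $\Sigma$.

The part $N_\varepsilon$ contributes $I+o(1)$, by Lemma 5(a),(b) and Step 1. The other part contributes the form
$$\int_S\big\langle\chi(M_\varepsilon-I)\,\Phi(s)\mu,\ \Phi(-\bar s)\mu'\big\rangle\,d\xi .$$
Apply Lemma 5(e) and (6) to both factors; the errors are uniform on $\operatorname{supp}\chi$. The measures $\kappa_\delta^2\chi(M_\varepsilon-I)\,d\xi$ have bounded variation and converge weakly to $T\mathsf M$. This proves (7).

**Step 3: choice of $T$.** Let $\rho$ be the maximal rank of $G$. Let $\sigma_k$ denote the $k$-th elementary symmetric function of the eigenvalues of a matrix. For $P\in\mathcal P$,
$$T^{-\rho}\det\big(I+TP^{1/2}G(s)P^{1/2}\big)\longrightarrow\sigma_\rho\big(P^{1/2}G(s)P^{1/2}\big)\qquad(T\to\infty),$$
uniformly in $P$ and locally uniformly in $s$.

The limit vanishes at $s_0$. It is not identically zero, because $G(s)$ is positive semidefinite of rank $\rho$ at all but isolated points of $i\mathbb R$. By Hurwitz's theorem and the compactness of $\mathcal P$, we can fix $T$ with the following property: for every $P\in\mathcal P$, the determinant is not identically zero and has a zero in $\{s\in\Sigma:|s-s_0|<\eta\}$.

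**Step 4: conclusion.** Pass to a subsequence with $JJ^*\to P$. Split $X_\delta=\operatorname{ran}J^*\oplus\ker J$, and identify the first summand with $\mathbb C^{nm}$ through the isometry $J^*(JJ^*)^{-1/2}$.

By (7), the block of $\mathcal K_\varepsilon(s)$ on $\ker J$ is $I+o(1)$. Its Schur complement is a holomorphic matrix converging locally uniformly to $I+TP^{1/2}G(s)P^{1/2}$. By Hurwitz's theorem, for small $\varepsilon$ this Schur complement is singular at some $s$ with $|s-s_0|<\eta$.

Then both $\mathcal K_\varepsilon(s)$ and its adjoint $\mathcal K_\varepsilon(-\bar s)$ have a kernel. So $s$ and $-\bar s$ are exponents, by (3). Lemma 5(c) excludes $\operatorname{Re}s=0$. The one with positive real part is at least as close to $s_0$ as the other. ∎

**Remark 7 (axial symmetry).** Suppose that $m=d$, $n=1$, $\omega_1=e_d$, and $L_\varepsilon(R\xi)=RL_\varepsilon(\xi)R^T$ for all orthogonal $R$ fixing $e_d$. Restrict all forms in the proof to equivariant $\mu$. By averaging over the group, $J$ maps this subspace onto $\mathbb Ce_d$ with the same bounds. Also by averaging, it suffices to check (3) for equivariant $\mu'$. So Proposition 6 holds with the scalar $\langle G(s)e_d,e_d\rangle$ in place of $G(s)$, and it produces a solution with $u(Rx)=Ru(x)$.

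## 4. Proof of Theorem 3

Let $E_\varepsilon$ be the elasticity operator with energy
$$W(e)=(\operatorname{tr}e)^2+4\sum_{j<d}e_{jd}^2+\varepsilon|e|^2 .$$
Define $L_\varepsilon$ by adding $\sum_{j<k<d}(\partial_ju_k-\partial_ku_j)^2$ to this energy. Expanding the squares gives
$$\langle L_0(\xi)w,w\rangle=|\xi|^2|w|^2+4\xi_dw_d\,\xi'\cdot w' .$$
The eigenvalues of $L_0(\xi)$ are $(|\xi'|\pm|\xi_d|)^2$ and $|\xi|^2$. So $Z=\{|\xi'|=|\xi_d|=2^{-1/2}\}$ and $p_\xi=(\xi',-\xi_d)$. Monotone convergence gives $\Lambda_\varepsilon\to\infty$.

Take $\omega_1=e_d$. By (4) and (5),
$$\langle G(s)e_d,e_d\rangle=2^{\nu-1}g(s)\cos\pi s .$$
This has an isolated zero at $s_0=1/2$, and $1/2<\nu$ because $d\ge4$. Remark 7 gives an equivariant homogeneous solution of $L_\varepsilon u=0$ outside a circular cone about $e_d$, with $|\lambda-\frac{3-d}2|<\eta$.

Equivariance forces $u'=f(|x'|,x_d)\,x'$. Hence $\partial_ju_k=\partial_ku_j$ for $j,k<d$, and so $E_\varepsilon u=0$.

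Finally, choose $A=\operatorname{diag}(a,\dots,a,1)$ mapping $\mathcal C$ onto the exterior of that cone. Replace $u$ by $Au(Ax)$ and $W(e)$ by $W(A^{-1}eA^{-1})$. This preserves the degree and gives the required solution in $\mathcal C$.

**Consequences.** Take $\eta<1/2$, so that $-\nu<\operatorname{Re}\lambda<0$. Then $u\in H^1(\Omega)$ is unbounded. Its boundary values vanish on $\partial\mathcal C$ and are Lipschitz on $\partial\Omega$. This proves assertion 1; for a real solution, take the real or imaginary part.

For assertion 2, use the approach regions $\{x:|x-y|<2\operatorname{dist}(x,\partial\Omega)\}$ for $y\in\partial\Omega$. In such a region $|y|\le3|x|$. So $u^*(y)\le C|y|^{\operatorname{Re}\lambda}$, and $u^*\in L^2(\partial\Omega)$.

Since $u$ is real analytic, it is nonzero somewhere in each approach region. By continuity and scaling, $u^*(y)\ge c|y|^{\operatorname{Re}\lambda}$ for all small $y$ in an open subcone of $\partial\mathcal C$. Given $p>\frac{2(d-1)}{d-3}$, choose $\eta$ so small that $p|\operatorname{Re}\lambda|>d-1$. Then $u^*\notin L^p$. Any $L^p$ solution with the same data would equal $u$, by uniqueness for the $L^2$ problem. So there is none.

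For assertion 3, choose $\eta$ so small that $p|\operatorname{Re}\lambda|>d$. Take $\zeta\in C_c^\infty(B(0,1))$ equal to $1$ near $0$. Then $\zeta u\in H^1_0(\Omega)\setminus L^p(\Omega)$, while $L(\zeta u)$ is bounded in $\Omega$. ∎

## 5. Proof of Theorem 4

We apply Proposition 6 with $s_0=0$. In both cases below,
$$G(s)=g(s)\cos(\pi s)\,A(s)\,D\,A(-s)^T,\tag{8}$$
where $D$ is a positive diagonal matrix and $A(s)$ is entire and real for real $s$. On $i\mathbb R$ we have $A(-s)^T=A(s)^*$, so $G$ and $A$ have equal rank there. It therefore suffices to show that $\operatorname{rank}A(0)$ is smaller than the generic rank of $A$.

### 5.1. Dimension three

Let $L_\varepsilon$ be given by (1). Then $L_0(\xi)w=0$ exactly when $\xi\odot w$ is diagonal and traceless. This matrix has rank at most two. So the condition says that $(\xi\cdot x)(w\cdot x)$ is a multiple of some $x_i^2-x_j^2$.

Hence $Z$ consists of the twelve unit vectors parallel to $e_i\pm e_j$. The corresponding $p_\xi=p_{-\xi}$ is parallel to $e_i\mp e_j$.

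Near a point $\xi_0\in Z$, the least eigenvalue of $L_0(\xi)$ is at most $C|\xi-\xi_0|^2$. Its reciprocal is not integrable on $S^2$, so $\Lambda_\varepsilon\to\infty$. By cubic symmetry and (4),
$$\mathsf M=\tfrac1{12}\sum_{\xi\in Z}p_\xi p_\xi^T\,\delta_\xi .$$

Let the $\omega_a$ be the directions of $\pm x$ and $\pm y$, where
$$x=(2,1,0),\qquad y=(1,t,0),\qquad1<t<2 .$$
None of them is orthogonal to a point of $Z$. Since $\cos\pi\nu=0$, formula (5) gives (8) with
$$A(s)c=\Big(\sum_{\xi\in Z,\ \omega_a\cdot\xi>0}c_\xi\,(\omega_a\cdot\xi)^{-\theta}p_\xi\Big)_{a=1}^4,\qquad\theta=\tfrac12-s .$$

The antipodal map splits $A$ into an even and an odd block, each of size $6\times6$. The rank of the odd block never exceeds its generic rank. So it suffices to find $t$ for which the even block is singular at $\theta=1/2$ and invertible at $\theta=1$.

Transposing, the even block is singular exactly when there is $(v,w)\neq0$ in $\mathbb C^3\times\mathbb C^3$ with
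$$p_\xi\cdot w=\Big|\frac{y\cdot\xi}{x\cdot\xi}\Big|^\theta\,p_\xi\cdot v\qquad\text{for all }\xi\in Z .$$
For $\theta>0$ put
$$\alpha_1=2^{-\theta},\qquad\alpha_2=t^\theta,\qquad\alpha_3=\Big(\frac{t+1}3\Big)^\theta,\qquad\alpha_4=(t-1)^\theta .$$
The directions $e_1\pm e_3$ give $w_1=\alpha_1v_1$ and $w_3=\alpha_1v_3$. The directions $e_2\pm e_3$ give $w_2=\alpha_2v_2$ and $w_3=\alpha_2v_3$. Since $\alpha_1\ne\alpha_2$, we get $v_3=w_3=0$. The directions $e_1\pm e_2$ then give
$$\alpha_1v_1-\alpha_2v_2=\alpha_3(v_1-v_2),\qquad\alpha_1v_1+\alpha_2v_2=\alpha_4(v_1+v_2).$$
The determinant of this system is
$$\Delta(\theta,t)=2\alpha_1\alpha_2+2\alpha_3\alpha_4-(\alpha_1+\alpha_2)(\alpha_3+\alpha_4).$$
Now
$$\Delta(\tfrac12,1)=\sqrt2-\frac{1+\sqrt2}{\sqrt3}>0,\qquad\Delta(\tfrac12,2)=4-3\sqrt2<0 .$$
So $\Delta(\frac12,t)=0$ for some $t\in(1,2)$. For this $t$,
$$\Delta(1,t)=-\tfrac13(t-1)(2t-1)\ne0,$$
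as required.

### 5.2. Dimensions $d\ge4$

Here the symbol must degenerate to higher order at isolated directions. The unknown $u$ consists of $w\in\mathbb R^2$ and tensors $u_j^l\in(e_j^\perp)^{\otimes l}$ for $1\le j,l\le d$. Put $u_j^{d+1}=0$ and $\xi^{(j)}=\xi-\xi_je_j$. Let $B(\xi)u$ have the components
$$b_0=\sum_{h=1}^d\xi_h(w_2-hw_1)e_h-\sum_{j=1}^d\xi_ju_j^1,\qquad 
b_j^l=\xi^{(j)}\otimes u_j^l-\xi_ju_j^{l+1}.$$
Set $L_\varepsilon(\xi)=B(\xi)^TB(\xi)+\varepsilon|\xi|^2I$.

*The set $Z$.* Suppose that $B(\xi)u=0$ and that $\xi$ has two nonzero coordinates. Then every $\xi^{(j)}$ is nonzero, so all $u_j^l$ vanish by descending induction on $l$. The equation $b_0=0$ then gives $w=0$. At $\xi=\pm e_j$, the kernel is spanned by the vector with $w=(1,j)$ and all tensors zero. So $Z=\{\pm e_1,\dots,\pm e_d\}$.

*The measure $\mathsf M$.* Let $\xi\in S$ be near $\pm e_j$ and put $t=|\xi^{(j)}|$. We claim that the least singular value of $B(\xi)$ is comparable to $t^{d+1}$.

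If $|B(\xi)u|\le1$, descending induction gives $|u_k^l|\le C$ for $k\ne j$, and $|u_j^l|\le Ct^{-d}$. The component $b_0$ then gives $|\xi_h(w_2-hw_1)|\le Ct^{-d}$ for all $h$. Use this for $h=j$ and for some $h\neq j$ with $|\xi_h|\ge t/\sqrt d$. It follows that $|u|\le Ct^{-d-1}$.

Conversely, take
$$w=(1,j),\qquad u_j^1=\xi_j^{-1}\sum_h\xi_h(j-h)e_h,\qquad u_j^{l+1}=\xi_j^{-1}\xi^{(j)}\otimes u_j^l\quad(l<d),$$
with the other tensors zero. Only $b_j^d$ is nonzero, and it is $O(t^{d+1})$. This proves the claim.

Thus $\operatorname{tr}L_\varepsilon(\xi)^{-1}\asymp(t^{2d+2}+\varepsilon)^{-1}$ near every point of $Z$. So $\Lambda_\varepsilon\to\infty$, and $\operatorname{tr}\mathsf M$ has positive mass at every point of $Z$.

*The rank drop.* Take $\omega_1$ in the direction $(1,\dots,1)$ and $\omega_2$ in the direction $(j^{-1/\nu})_{j=1}^d$. By (4) and (5), formula (8) holds. Up to zero rows and nonzero row factors, $A(s)$ has the columns
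$$(1,\ j,\ j^\theta,\ j^{1+\theta})^T,\qquad j=1,\dots,d,\qquad\theta=1-s/\nu .$$
At $s=0$ two rows coincide, so the rank is at most $3$. At $\theta=1/2$ the first four columns form a generalized Vandermonde matrix, so the rank is $4$. ∎

## 6. Proof of Theorem 1

Fix $p>2^*$, so that $p\nu>d$. By Theorem 4 there are $L$, $F$ and an exponent $s_*$ with $0<\operatorname{Re}s_*<\nu-d/p$.

**Step 1: replace the cones by a potential.** Take a smooth $h_0\ge0$ on $S$ that is positive exactly on the interior of $F$. Put $h_N=Nh_0+1/N$. By Lemma 5, $\mathcal L(0)$ is Hermitian and coercive. So the operators $R_N=(\mathcal L(0)+h_N)^{-1}:H^{-1}\to H^1$ are uniformly bounded.

They converge strongly to the Dirichlet inverse $R_\infty$ of $\mathcal L(0)$ on $S\setminus F$. Indeed, any weak limit $U$ of $U_N=R_Nf$ vanishes on $F$ and solves the Dirichlet problem. The convergence is strong because
$$\langle\mathcal L(0)U_N,U_N\rangle\le\langle f,U_N\rangle\to\langle f,U\rangle=\langle\mathcal L(0)U,U\rangle .$$

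The operator $\mathcal L(s)-\mathcal L(0)$ has order one, so it is compact from $H^1$ to $H^{-1}$. Hence
$$Y_N(s)=I+R_N\big(\mathcal L(s)-\mathcal L(0)\big)$$
converges in norm to $Y_\infty(s)$, locally uniformly in $s$.

The limit is invertible at $0$ and has a kernel at $s_*$. By the analytic Fredholm theorem, it is invertible on small circles about $s_*$. If infinitely many $Y_N$ were invertible throughout such a disc, the maximum modulus principle would bound their inverses at $s_*$ uniformly. This is impossible, since $Y_\infty(s_*)$ has a kernel.

So there are a smooth $h=h_N>0$, a number $s$ with $0<\operatorname{Re}s<\nu-d/p$, and a smooth $U\ne0$ with $(\mathcal L(s)+h)U=0$. Put $V_0(x)=h(x/|x|)\,|x|^{-2}$ and $u=r^{s-\nu}U$. Then
$$(L+V_0)u=0\ \text{ off }0,\qquad u\in H^1_{\rm loc},\qquad u\notin L^q\text{ near }0\text{ for some }q<p .\tag{9}$$

**Step 2: smooth the potential.** Choose a smooth $V_1>0$ equal to $V_0$ for $|x|\ge1$. Then $V_1\asymp(1+|x|)^{-2}$ and $|\nabla V_1|\le CV_1^{3/2}$. With $x_n=2^ne_1$, set
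$$v(x)=1+\sum_{n\ge1}n^2V_1\big(n(x-x_n)\big).$$
The series converges in $C^\infty_{\rm loc}$. Its $n$-th term is at most $C\min(n^2,|x-x_n|^{-2})$, which gives the growth bound in Theorem 1. Each term satisfies the scale-invariant gradient bound, and hence so does $v$. Moreover,
$$v_n:=v(\cdot+x_n)\longrightarrow v_\infty:=1+V_0\qquad\text{locally uniformly on }\mathbb R^d\setminus\{0\}.$$

**Step 3: no a priori estimate.** We claim that for no $z\in\mathbb C$ is there an estimate
$$\|\varphi\|_p\le C\|(z+L+v)\varphi\|_p\qquad(\varphi\in C_c^\infty).\tag{10}$$
Suppose that (10) holds. By translation it holds for every $v_n$ with the same constant.

Choose a ball $B$ centred at $0$, so small that $z+L$ is coercive on $H_0^1(B)$. For $n\le\infty$, let $\mathcal G_n$ be the Dirichlet inverse of $z+L+v_n$ on $B$; for $n=\infty$ the form is bounded by Hardy's inequality. These operators are uniformly bounded from $L^2(B)$ to $H^1_0(B)$. Since $C_c^\infty(B\setminus\{0\})$ is dense in $H_0^1(B)$, we have $\mathcal G_nf\rightharpoonup\mathcal G_\infty f$.

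Let $f\in C_c^\infty(B)$ and $u_n=\mathcal G_nf$, which is smooth. The $v_n$ are uniformly bounded on $B\setminus\frac18B$. So interior and boundary elliptic estimates give
$$\|u_n\|_{W^{1,p}(B\setminus\frac14B)}\le C\|f\|_p .$$
Take $\zeta\in C_c^\infty(B)$ equal to $1$ on $\frac12B$, and apply (10) to $\zeta u_n$. We obtain $\|u_n\|_{L^p(B)}\le C\|f\|_p$. Hence $\mathcal G_\infty$ is bounded on $L^p(B)$.

It also maps $L^2$ to $L^{2^*}$. By interpolation, for $2\le q<p$ it maps $L^q$ to $L^{\tilde q}$, where
$$\frac1{\tilde q}-\frac1p=\vartheta\Big(\frac1q-\frac1p\Big),\qquad\vartheta=\frac{1/2^*-1/p}{1/2-1/p}<1 .$$
With $u$ from (9), the function $w=\zeta u\in H_0^1(B)$ satisfies
$$w=\mathcal G_\infty\big([L,\zeta]u+(z+1)w\big),$$
and $[L,\zeta]u$ is bounded. Iterating, we get $w\in L^q$ for all $q<p$. This contradicts (9) and proves the claim.

**Step 4: conclusion.** A resolvent point $z$ of a realization in $L^p$ would give (10). Suppose instead that $\bar z$ is a resolvent point of a realization $A$ in $L^{p'}$. Then for $\varphi\in C_c^\infty$ and $f\in L^{p'}$,
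$$\langle\varphi,f\rangle=\big\langle(z+L+v)\varphi,\ (\bar z-A)^{-1}f\big\rangle ,$$
which again gives (10). ∎

## 7. Proof of Proposition 2

**(a)** Let $H=L+v$ be the form sum, and let $\operatorname{Re}z\ge0$, $z\ne0$. By scaling, assume $|z|=1$. The form of $z+H$ has modulus at least $c\|u\|_{H^1}^2$, with $c$ independent of $v$. This persists after conjugation by $e^\phi$, for bounded Lipschitz $\phi$ with $|\nabla\phi|\le c_0$ and $c_0$ small.

Sobolev's inequality then gives, for unit cubes $E,E'$,
$$\|1_E(z+H)^{-1}1_{E'}\|_{L^2\to L^{2^*}}\le Ce^{-c_0\operatorname{dist}(E,E')} .$$
Hölder's inequality on $E'$ and summation over cubes bound the resolvent on $L^{2^*}$. Duality, interpolation and rescaling give $\|z(z+H)^{-1}\|_{L^p\to L^p}\le C$ in the stated range. This proves (a).

**(b)** Put $V_\tau=V+\tau$, $\rho=|V_\tau^{-1}|^{1/2}\le\tau^{-1/2}$ and $\beta=\beta(\tau)$. Differentiating $V_\tau^{-1}$ gives $|\nabla\rho|\le\beta/2$.

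Write $V_\tau=P^{1/2}(I+iB)P^{1/2}$, with $P=\operatorname{Re}V_\tau$, $B=B^*$ and $|B|\le K$. Then $\operatorname{Re}V_\tau^{-1}\ge(1+K^2)^{-1}P^{-1}$, so $P\ge c\rho^{-2}$.

Fix $R\ge1$, and take $\tau$ so large that $R\beta$ is small. Then $R\rho$ has small Lipschitz constant. So there are balls $B_j=B(x_j,R\rho_j)$, with $\rho_j=\rho(x_j)$, whose overlap is bounded in terms of $d$, and functions $\chi_j\in C_c^\infty(B_j)$ with
$$\sum\chi_j^2=1,\qquad|D^k\chi_j|\le C(R\rho_j)^{-k}\quad(k\le2).$$
On $B_j$ we have $\rho\asymp\rho_j$, and Gronwall's inequality gives $|V_\tau V_\tau(x_j)^{-1}-I|\le CR\beta$.

For $\operatorname{Re}z\ge0$ set
$$\mathcal T=z+V_\tau-\sum Q^{hk}\partial_h\partial_k,\qquad 
Nu=|D^2u|+\rho^{-1}|Du|+(|z|+\rho^{-2})|u|+|V_\tau u| .$$
Then $\|Nu\|_p$ is a complete norm on the stated domain $\mathcal D$. This follows from $\rho^{-2}|u|\le|V_\tau u|$ and the interpolation inequality for $Du$ on each $B_j$.

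Let $\mathcal T_j$ and $N_j$ be obtained by freezing the coefficients at $x_j$. Sectoriality gives
$$|\mathcal T_j(\xi)^{-1}|\le C(|z|+\rho_j^{-2}+|\xi|^2)^{-1}.$$
The $\xi$-derivatives of $\mathcal T_j(\xi)$ do not involve $V$. So Mikhlin's theorem gives $\|N_j\mathcal T_j^{-1}f\|_p\le C\|f\|_p$, where the potential term is estimated from the equation.

Let $\omega_Q$ be the modulus of continuity of the $Q^{hk}$. On $B_j$ we have $Nu\asymp N_ju$ and $N(\chi_ju)\le CNu$, as well as
$$|\mathcal T(\chi_ju)-\chi_j\mathcal T_ju|+|\mathcal T_j(\chi_ju)-\chi_j\mathcal Tu|\le C\epsilon\,Nu,\qquad\epsilon=R^{-1}+R\beta+\omega_Q(R\tau^{-1/2}).$$
Hence $\mathcal R=\sum_j\chi_j\mathcal T_j^{-1}\chi_j$ maps $L^p$ boundedly into $\mathcal D$, and
$$\|\mathcal T\mathcal R-I\|_{L^p\to L^p}+\|\mathcal R\mathcal T-I\|_{\mathcal D\to\mathcal D}\le C\epsilon .$$
Choose $R$ large and then $\tau$ large. Then $\mathcal T$ is invertible and $\|z\mathcal T^{-1}\|_{L^p\to L^p}\le C$ for all $\operatorname{Re}z\ge0$. Since $\mathcal D$ is dense in $L^p$, this proves (b). ∎
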